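\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\epsilon}{\varepsilon}

\title{The dimension of Liouville quantum gravity geodesics for small $\gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
For $\gamma\in(0,2)$ and a planar Gaussian free field $h$, let $D_h$ be the $\gamma$-Liouville quantum gravity metric. Its geodesics are fractal curves of the plane. For small $\gamma$, their Euclidean dimension was known to be larger than $1$ and at most $1+O(\gamma)$. We determine it to first order. As $\gamma\to0$, almost surely, the Hausdorff and Minkowski dimensions of all geodesics are $1+(\kappa+o(1))\gamma^{4/3}$, where $\kappa>0$ is an explicit multiple of the ground state energy of a curve in a Brownian potential. The proof controls the length of the skeleton of a geodesic, scale after scale, by means of greedy lattice animals.

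\section{Introduction and main results}

\subsection{The Liouville quantum gravity metric}

Let $h$ be a whole-plane Gaussian free field (GFF). It has covariance $\ln(1/|x-y|)$ on test functions of mean zero, and average zero on the unit circle. Let $\gamma\in(0,2)$. The $\gamma$-Liouville quantum gravity (LQG) metric $D_h$ was constructed in \cite{DDDF,GM} as a limit of first passage percolation with weight $e^{\xi h}$. It is defined up to a deterministic factor. We denote its Hausdorff dimension by $d_\gamma$ and set
\[
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \lambda=1-\xi Q .
\]
One has $2+\gamma^2/2\le d_\gamma\le 2+\gamma^2/2+\sqrt2\gamma$ \cite{Ang,GP19}, so that $\xi\sim\gamma/2$ as $\gamma\to0$.

For a length metric $D$, we write $D(x,y;U)$ for the infimum of the lengths of the paths from $x$ to $y$ inside $U$. We write $\int_P w\,dD$ for the integral of $w$ along a path $P$ against $D$-length, and $w\cdot D$ for the length metric in which $P$ has length $\int_Pw\,dD$. The following properties hold whenever $g$ is a whole-plane GFF plus a possibly random continuous function.
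\begin{enumerate}
\item[(P1)] Almost surely, $D_g$ is a length metric which induces the Euclidean topology.
\item[(P2)] For $U$ open, $D_g(\cdot,\cdot;U)$ is almost surely a measurable function of $g|_U$.
\item[(P3)] Almost surely, $D_{g+f}=e^{\xi f}\cdot D_g$ for every continuous $f$.
\item[(P4)] If $\Phi$ is a direct similarity of ratio $r$, then almost surely $D_g(\Phi\cdot,\Phi\cdot)=r^{\xi Q}D_{g\circ\Phi}$.
\item[(P5)] If $F$ is a closed disc inside an open disc $U$, then $\sup_{x,y\in F}D_h(x,y;U)$ has finite moments of all orders $p\in(0,4d_\gamma/\gamma^2)$.
\end{enumerate}
For (P1)--(P4) see \cite{GM}, and \cite{GMconf} for rotations. Property (P5) is proved in \cite{DFGPS}.

\subsection{Geodesics}

A geodesic is a non-constant path, defined on a compact interval, whose length is the distance between its endpoints. Finding the Euclidean dimension of LQG geodesics is one of the open problems of \cite{GM,DDG}. The answer is not known for any $\gamma$.

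Miller and Qian \cite{MQ} showed that this dimension is less than $2$. Gwynne and Pfeffer \cite{GP19,GP22} bounded it from above by
\[
1-\lambda+\xi\big(\sqrt{2+2\lambda+\xi^2}-\xi\big),
\]
which is $1+O(\gamma)$. Their length estimates were recently refined in \cite{Improved} to improve the bounds on $d_\gamma$. In the other direction, Fan and Goswami \cite{FG} proved that the dimension is larger than $1$, using the criterion of Aizenman and Burchard \cite{AB}. Ding and Zhang \cite{DZ} had proved a discrete counterpart for small $\xi$. These results do not identify the order in $\gamma$ of the excess over $1$. The exponent $4/3$ first appeared in this subject in the bound $\lambda\ge c\,\xi^{4/3}/\ln(1/\xi)$ of Ding and Goswami \cite{DG}.

\subsection{Curves in a Brownian potential}

Let $L$ be a power of $2$. Let $\cU=\cU_L$ be the set of continuous functions $u:[0,1]\to\R$ which vanish at $0$ and $1$ and are affine on each $[j/L,(j+1)/L]$. Given independent standard two-sided Brownian motions $B_j$, set
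\[
\cE(u)=\frac12\int_0^1u'^2,\qquad V(u)=L^{-1/2}\sum_{j=1}^{L-1}B_j\big(u(j/L)\big),\qquad M_L=\sup_{u\in\cU}\big(V(u)-\cE(u)\big).
\]
The next statement is part of Theorem 2 of Otto, Palmieri and Wagner \cite{OPW}, whose height function is $x\mapsto Lu(x/L)$.

\begin{theorem}[\cite{OPW}]\label{t:opw}
There is a constant $\alpha\in(0,\infty)$ such that $M_L/\ln L\to\alpha$ in $L^2$.
\end{theorem}

By Brownian scaling, for all $\sigma,\beta>0$,
\begin{equation}\label{e:scaling}
\sup_{\cU}(\sigma V-\beta\cE)\ \text{ has the law of }\ \sigma^{4/3}\beta^{-1/3}M_L .
\end{equation}

\subsection{Main results}

We write $\dim_H$ and $\overline\dim_M$ for the Euclidean Hausdorff and upper Minkowski dimensions. Set
\[
c_*=(2\pi)^{2/3}\alpha,\qquad \kappa=\frac{c_*}{3\cdot 2^{4/3}}=\frac\alpha3\Big(\frac\pi2\Big)^{2/3}.
\]

\begin{theorem}\label{t:main}
For every $\epsilon>0$ there is $\gamma_0>0$ such that the following holds for all $\gamma<\gamma_0$. Almost surely, for every continuous function $f$ and every geodesic $P$ of $D_{h+f}$,
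\[
1+(\kappa-\epsilon)\gamma^{4/3}\le\dim_HP\le\overline\dim_MP\le1+(\kappa+\epsilon)\gamma^{4/3}.
\]
\end{theorem}

The constant $\alpha$ is not known explicitly. It disappears from the following form of the result.

\begin{corollary}\label{c:main}
Theorem \ref{t:main} also holds with the bounds $1+(\frac16\pm\epsilon)(d_\gamma-2)$.
\end{corollary}

The exact value of the dimension for a fixed $\gamma$ remains open.

\paragraph{Plan of the proof of Theorem \ref{t:main}.}
We group the scales in blocks of ratio $\rho=e^{-m}$, with $m$ close to $\xi^{-3/4}$. On one block the metric is a multiple of $e^{\xi\phi}\cdot T_\rho$. Here $\phi$ is a smooth field carrying the scales between $\rho$ and $1$, and $T_\rho$ is a metric with range of dependence of order $\rho$. Put $\Lambda=c_*\xi^{4/3}m$. Up to errors $o(\Lambda)$, we prove that
\begin{itemize}
\item[$(i)$] every path crossing a unit distance satisfies $\int(1+t\xi\phi)\,dT_\rho\ge1-t^{4/3}\Lambda$ for $t$ near $1$;
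\item[$(ii)$] a geodesic crossing a unit distance satisfies $\int(1+\xi\phi)\,dT_\rho\le1-\Lambda$.
\end{itemize}
The integral in $(i)$ is an affine function of $t$. For a geodesic it must therefore be close to the tangent of $1-t^{4/3}\Lambda$ at $t=1$. Its value at $t=0$, which is the length of the geodesic, is then close to $1+\Lambda/3$. Multiplying these factors over the blocks gives the dimension $1+\Lambda/(3m)$.

There are two difficulties. First, $\Lambda\to0$, so we cannot afford to lose a constant factor per block. We need to know that the continuum metric is Euclidean with precision $o(\Lambda)$. Second, the estimates fail at some places at every scale, and a geodesic could gather most of its Euclidean length there.

\paragraph{Origin of the ideas.}
The scheme comes from Gou\'er\'e and Th\'eret \cite{GT}, who build on Kesten \cite{Kesten86}. In the Boolean model, they bound the length of the skeleton of a geodesic by confronting its travel time with a lower bound valid for all skeletons, and they absorb the exceptional regions in a greedy path estimate. We do this at every scale, and we replace their use of the BK inequality by skeletons with separated points.

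Lemma \ref{l:greedy} is a version of the estimates of \cite{CGGK,Martin}. The variance bound in Section \ref{s:euclid} follows Kesten \cite{Kesten93}. The white noise decomposition is the one used in \cite{DF}. Comparing the lengths of one path for two values of the parameter is an idea of \cite{GP19}. The replacement of length by Dirichlet energy is discussed in \cite{OPW} and carried out for a white noise isoperimetric problem in \cite{COP}. We recall that the qualitative convergence of the LQG metric to the Euclidean one as $\gamma\to0$ has been studied by Kavvadias. We do not use it, as we need a rate.

\subsection{Organization of the paper}

Section \ref{s:local} treats one block of scales. Section \ref{s:proofs} assembles the blocks and proves Theorem \ref{t:main} and Corollary \ref{c:main}. The appendices contain Gaussian estimates and a deterministic approximation lemma. The Borell--TIS, Dudley and Sudakov--Fernique inequalities can be found in \cite{AT}.

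\section{Control on the skeleton of a geodesic}\label{s:local}

\subsection{Fields, metrics, skeletons}

\paragraph{Conventions.}
The letters $C,c$ denote positive universal constants which may change from line to line. The parameter $\xi$ is always assumed small enough, and $o(1)$ refers to $\xi\to0$. We set $\delta=\xi^{3/5}$ and $e_1=(1,0)$.

\paragraph{White noise decomposition.}
Fix a smooth radial function $\vartheta$ supported in $B(0,1/2)$ with $\int\vartheta^2=1$. Let $W$ be a white noise on $\R^2\times(0,\infty)$. For $0\le a<b<\infty$ set
\[
\phi_{a,b}(x)=\int_a^b\int_{\R^2}\vartheta\Big(\frac{x-y}r\Big)r^{-3/2}\,W(dy,dr).
\]
If $a>0$, this is a smooth field with variance $\ln(b/a)$ and covariance at most $\ln_+(b/|x-y|)$. If $a=0$, it is a random distribution. Put $\Psi(s)=\frac1{2\pi}\int_s^\infty v\,\hat\vartheta(v)^2dv$. This function decreases from $1$ to $0$ faster than any power, and $1-\Psi(s)\le Cs^2$. By Plancherel's formula,
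\begin{equation}\label{e:spectral}
\Var\int\phi_{a,b}\,g=\frac1{2\pi}\int|\hat g(\omega)|^2\,\frac{\Psi(a|\omega|)-\Psi(b|\omega|)}{|\omega|^2}\,d\omega .
\end{equation}
For $a=0$ and $b\to\infty$ we recover the GFF. Since $\phi_{1,b}-\phi_{1,b}(0)$ converges to a smooth field, we may assume that $h-\phi_{0,1}$ is a continuous Gaussian field.

\paragraph{Metrics and sites.}
Define $T_r=r^\lambda D_{\phi_{0,r}}$. By (P3),
\begin{equation}\label{e:weyl}
T_b=(b/a)^\lambda\,e^{\xi\phi_{a,b}}\cdot T_a\qquad(0<a<b).
\end{equation}
The \emph{site} of a point $x$ at scale $r$ is the $q\in\Z^2$ such that $x\in rq+[-r/2,r/2)^2$. The change of variables $z\mapsto rq+rz$ turns $W$ into a new white noise. By (P4), $r^{-1}T_{sr}(rq+r\cdot,rq+r\cdot)$ is the metric $T_s$ built from this new noise. If $Z$ is a random variable or an event, $Z_{r,q}$ denotes its version built from the new noise.

We call $Z$ \emph{local} if it depends only on $W$ restricted to $B(0,6)\times(0,1]$. In that case, for fixed $r$, the $Z_{r,q}$ with $q$ in a given class modulo $12$ are i.i.d. The variables
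\begin{align*}
T^-&=\inf\{T_1(x,y):|x|\le2,\ |x-y|=1\},\\
T^+&=\sup\{T_1(x,y;B(x,3)):|x|\le2,\ |x-y|=1\}
\end{align*}
are local by (P2). For $T^-$, stop each path when it first hits $\partial B(x,1)$. We have $0<T^-\le T^+$ by (P1), and $\|T^+\|_{100}<\infty$ by (P3) and (P5).

Any point of $\overline B(0,2)$ can be joined to $0$ by two unit steps. Hence
\begin{equation}\label{e:diam}
T_1(x,y;B(0,5))\le4T^+\qquad\text{for }x,y\in\overline B(0,2).
\end{equation}
Let $P$ be a path of diameter larger than $2r$, and let $\cA$ be the set of the sites of its points at scale $r$. For $q\in\cA$, the part of $P$ in $\overline B(rq,2r)$ has $T_r$-length at least $rT^-_{r,q}$. Each point lies in at most $25$ such balls, so
\begin{equation}\label{e:length}
\int_PdT_r\ge\frac r{25}\sum_{q\in\cA}T^-_{r,q}.
\end{equation}

\paragraph{Skeletons.}
An \emph{$r$-skeleton} is a sequence $(a_0,\dots,a_N)$ such that $|a_{i+1}-a_i|\le(1+\delta)r$ and $|a_i-a_j|\ge r$ for $i\ne j$. We identify it with a polygonal path. A sequence is \emph{inscribed} in a path if the path visits its points in order.

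The \emph{last exit $r$-skeleton} of a path starts from its first point $a_0$. As long as the endpoint of the path is at distance at least $r$ from $a_i$, we let $a_{i+1}$ be the position at the last visit to $\overline B(a_i,r)$. For a finite sequence with steps at most $\delta r$, we let instead $a_{i+1}$ be the term which follows the last term in $B(a_i,r)$. In both cases we get an inscribed $r$-skeleton whose last point is within distance $r$ of the endpoint.

A polygonal path is \emph{spanning} if it starts from some $x\in\overline B(0,1)$, stays in $\overline B(x,1)$, and ends at distance at least $1-\delta$ from $x$.

\subsection{Main result}

Fix $\epsilon\in(0,1/10)$. From now on, how small $\xi$ must be may depend on $\epsilon$. Let $L$ be the smallest power of $2$ with $\ln L\ge\xi^{-3/4}$, and set
\[
\rho=1/L,\qquad m=\ln L,\qquad\Lambda=c_*\xi^{4/3}m,\qquad\phi=\phi_{\rho,1}.
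\]
Write $S=\sup_{B(0,5)}|\phi|$ and $G=\rho\sup_{B(0,5)}|\nabla\phi|$. Note that
\[
\xi\sqrt m=o(\delta),\qquad\delta=o(\Lambda),\qquad\Lambda=o(1),\qquad\xi m\le C\xi^{1/4}.
\]

\begin{theorem}\label{t:local}
For a suitable choice of the deterministic factor in the metric, $\|T^+\|_{100}\le C$ and there is a local event $\cG$, with $\P(\cG)\ge1-\xi^8$, on which $T^-\ge1-\delta$ and the following holds. Let $f$ be continuous, with oscillation at most $2\sqrt m$ on $B(0,5)$. Let $P$ be a geodesic of $e^{\xi f}\cdot T_1$ starting from $x\in\overline B(0,1)$.
\begin{enumerate}
\item If $P$ ends at its first visit to $\partial B(x,1)$, then $\int_PdT_\rho\le1+(\frac13+C\epsilon)\Lambda$.
\item If $(b_0=x,\dots,b_n)$ is inscribed in $P$, has steps at most $\delta\rho$ and satisfies $|b_n-x|\ge1$, then its Euclidean length is at least $1+(\frac13-C\epsilon)\Lambda$.
\end{enumerate}
\end{theorem}

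\paragraph{Plan of the proof.}
Section \ref{s:greedy} contains the greedy estimate. In Section \ref{s:euclid} we show that $T^-$ and $T^+$ are close to a common constant. Section \ref{s:polygon} proves $(i)$ of the introduction for Euclidean length. Section \ref{s:lambda} gives the lower bound on $\lambda$ behind $(ii)$. We conclude in Section \ref{s:prooflocal}.

\subsection{Greedy animals}\label{s:greedy}

An \emph{animal} is a finite subset of $\Z^2$ which is connected for the relation $\|q-q'\|_\infty\le3$. The sites at scale $r$ of a path, or of the vertices of an $r$-skeleton, form an animal.

A random subset of $\Z^2$ is \emph{$p$-sparse} if it is covered by at most $145$ random sets $\cB'$, each satisfying $\P(A\subset\cB')\le p^{|A|}$ for all finite $A$. If $E$ is a local event with $\P(E)\le p$, then $\{q:E_{r,q}\text{ holds}\}$ is covered by $144$ such sets.

\begin{lemma}\label{l:greedy}
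Let $\cB$ be $p$-sparse, $q_0\in\Z^2$ and $n\ge1$. With probability at least $1-Ce^{-n}$, every animal $\cA$ containing $q_0$ satisfies $|\cA\cap\cB|\le C\sqrt p\,|\cA|+Cn$.
\end{lemma}

\begin{proof}
It is enough to treat one of the sets $\cB'$. Let $C_1$ be a large constant and $\theta=C_1\sqrt p/12$. We may assume $\theta\le1$. Suppose that $j=|\cA\cap\cB'|$ exceeds both $n$ and $C_1\sqrt p\,|\cA|$. A walk around a spanning tree of $\cA$ lists $\cA\cap\cB'$ as $q_1,\dots,q_j$ with
\[
\sum_{i=1}^j\|q_i-q_{i-1}\|_1\le12|\cA|\le j/\theta .
\]
There are at most $\big(e\sum_{v\in\Z^2}e^{-\theta\|v\|_1}\big)^j\le(C/\theta^2)^j$ such lists. Each lies in $\cB'$ with probability at most $p^j$. If $C_1$ is large, then $Cp/\theta^2\le1/e$. Sum over $j>n$.
\end{proof}

\subsection{Comparison with the Euclidean metric}\label{s:euclid}

The following estimate may be of independent interest.

\begin{prop}\label{p:euclid}
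There is a deterministic $\mathfrak c=\mathfrak c(\gamma)>0$ such that $\|T^+\|_{100}\le C\mathfrak c$ and, with probability at least $1-\xi^{10}$, both $T^-/\mathfrak c$ and $T^+/\mathfrak c$ are within $C\xi\ln(1/\xi)$ of $1$.
\end{prop}

\begin{proof}
Choose a universal $p_0\in(0,1/2)$ such that $C\sqrt{p_0}\le1/2$ in Lemma \ref{l:greedy}. Multiply the metric by a constant so that $\P(T^-<1)\le p_0\le\P(T^-\le1)$. Set
\[
R=\|T^+\|_{100}\in[1/2,\infty),\qquad K=(R/\xi)^{1000}.
\]
At this stage we know nothing about the size of $R$. We will show that $T=T_1$ is nearly Euclidean at scale $K$, and deduce an inequality which forces $R\le C$. We use repeatedly that $K$ is large and $R\le K^{0.001}$. Write $T_q^\pm=T^\pm_{1,q}$. Let $T^\pm(K)$ be defined as $T^\pm$, for the same metric $T$, with the radii $1,2,3$ replaced by $K,2K,3K$.

\medskip\noindent\emph{Step 1: crude bounds.}
Let $\tau=T(0,Ke_1)$ and $\mu=\E\tau/K$. By \eqref{e:diam}, $\|\tau\|_{100}\le CKR$.

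Let $\Xi$ be the maximum of $|\sum_q(T_q^+-\E T^+)|$, the sum running over one row or one column of $\Z^2\cap[-4K,4K]^2$. Apply the Marcinkiewicz--Zygmund inequality in each class modulo $12$, and take the maximum over the $CK$ lines. This gives $\|\Xi\|_{100}\le CK^{0.51}R\le CK$. Joining two points along a row and a column, we obtain
\begin{equation}\label{e:crude}
T^+(K)\le CKR+C\Xi .
\end{equation}

By Lemma \ref{l:greedy} and \eqref{e:length}, there is a random $n_0$, with a universal exponential tail, such that every path from $0$ with $n$ sites and diameter larger than $2$ has length at least $(n/2-n_0)/25$. It follows that $\mu\ge c$. It also follows that $T$-bounded sets are bounded, so that $T$-geodesics exist between all pairs of points.

\medskip\noindent\emph{Step 2: variance.}
Let $\tau^{(q)}$ and $\widetilde T_q^+$ be the values of $\tau$ and $T_q^+$ after $W$ has been resampled above the unit square centered at $q$. This changes $\phi_{0,1}$ only inside $B(q,3/2)$.

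Take a geodesic from $0$ to $Ke_1$. If it avoids $\overline B(q,2)$, then $\tau^{(q)}\le\tau$ by (P2). Otherwise, replace its part between the first and the last visit to this ball and use \eqref{e:diam}. This gives $\tau^{(q)}\le\tau+4\widetilde T_q^+$. By Step 1, the second case occurs for at most $Cn$ sites, all within distance $Cn$ of $0$, where $n=1+\tau+n_0$.

The variable $H=\sup_q(1+|q|)^{-1/20}\widetilde T_q^+$ satisfies $\|H\|_{100}\le CR$, since each $\widetilde T_q^+$ has the law of $T^+$. By the Efron--Stein and Cauchy--Schwarz inequalities,
\[
\Var\tau\le\sum_q\E(\tau^{(q)}-\tau)_+^2\le C\,\E[n^{1.1}H^2]\le C(KR)^{1.1}R^2\le CK^{1.11}.
\]

\medskip\noindent\emph{Step 3: uniformity.}
Consider the pairs $(x,y)$ with $|x|\le3K$ and $|x-y|=K$. For each of them, $T(x,y)$ has the law of $\tau$ by (P4). Choose $CK^{0.3}$ of them such that every pair is within distance $K^{0.9}$ of a chosen one. Outside an event of probability $CK^{-0.4}$, two things hold:
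\begin{itemize}
\item all chosen pairs satisfy $|T(x,y)-\mu K|\le K^{0.95}$, by Chebyshev's inequality;
\item $T_q^+\le K^{0.05}$ for all $|q|\le5K$, by Markov's inequality.
\end{itemize}
By \eqref{e:diam}, all pairs then satisfy $|T(x,y)-\mu K|\le CK^{0.95}$.

If moreover $|x|\le2K$, a geodesic from $x$ to $y$ stays in $B(x,3K)$. Otherwise its length would be at least $T(x,\partial B(x,K))+T(y,\partial B(y,K))\ge2\mu K-CK^{0.95}$. We have proved that
\begin{equation}\label{e:largescale}
\P\big(|T^\pm(K)-\mu K|\le CK^{0.95}\text{ for both signs}\big)\ge1-CK^{-0.4}.
\end{equation}
On the complementary event we use \eqref{e:crude}. This yields
\begin{equation}\label{e:moment}
\|T^+(K)\|_{100}\le C\mu K+CKR\,K^{-0.004}+CK\le C\mu K .
\end{equation}

\medskip\noindent\emph{Step 4: back to scale one.}
By \eqref{e:weyl}, $T_1=K^\lambda e^{\xi\phi_{1/K,1}}\cdot T_{1/K}$. Let $S_K=\sup_{B(0,5)}|\phi_{1/K,1}|$. By scaling, $T^\pm$ lies within a factor $e^{\xi S_K}$ of $K^{\lambda-1}$ times a copy of $T^\pm(K)$ which is independent of $S_K$. Lemma \ref{l:sup} gives $\P(S_K>C\ln K)\le1/K$ and $\|e^{\xi S_K}\|_{100}\le CK^{C\xi}$.

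Set $\mathfrak c=K^\lambda\mu$. By \eqref{e:moment}, $R\le CK^{C\xi}\mathfrak c$. By \eqref{e:largescale}, with probability at least $1-CK^{-0.4}$,
\begin{equation}\label{e:back}
K^{-C\xi}(1-CK^{-0.05})\le T^-/\mathfrak c\le T^+/\mathfrak c\le K^{C\xi}(1+CK^{-0.05}).
\end{equation}
As $\P(T^-\le1)\ge p_0$, this implies $\mathfrak c\le2K^{C\xi}$. Therefore $R\le CK^{C\xi}\le C(R/\xi)^{C\xi}$. Since $R$ is finite and $\xi$ is small, we get $R\le C$. Thus $(2\xi)^{-1000}\le K\le(C/\xi)^{1000}$. The proposition now follows from \eqref{e:back} and from $R\le CK^{C\xi}\mathfrak c$.
\end{proof}

From now on the metric is normalized so that $\mathfrak c=1$.

\subsection{Lower bound on the weighted length of a polygonal path}\label{s:polygon}

For $u:[0,1]\to\R$, set
\[
X(u)=\int_0^1\phi(s,u(s))\,ds,\qquad\chi_u(s,y)=\mathbf 1_{\{0<y<u(s)\}}-\mathbf 1_{\{u(s)<y<0\}},
\]
with $\chi_u=0$ if $s\notin[0,1]$. Then $X(u)-X(0)=\int\chi_u\,\partial_2\phi$. By \eqref{e:spectral}, for $u,v\in\cU$,
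\begin{equation}\label{e:increments}
\E\big(X(u)-X(v)\big)^2\le2\pi\|\chi_u-\chi_v\|_2^2=2\pi\int_0^1|u-v|\le2\pi\,\E\big(V(u)-V(v)\big)^2 .
\end{equation}
The last inequality is the trapezoidal rule for $|u-v|$, which is convex on each $[j/L,(j+1)/L]$.

\begin{prop}\label{p:polygon}
Let $t\in[1/2,2]$. There is a local event of probability at least $1-\xi^{10}$ on which $S\le Cm$, $G\le C\sqrt m$, and every spanning polygonal path $\Gamma$ satisfies
\[
\int_\Gamma(1+t\xi\phi)\,ds\ge1-(t^{4/3}+\epsilon^2)\Lambda .
\]
\end{prop}

\begin{proof}
By Lemma \ref{l:sup}, the bounds on $S$ and $G$ fail with probability at most $e^{-m}$. Assume that they hold.

Fix $C\delta^{-3}$ pairs of points at unit distance such that the endpoints of any spanning path are within $3\delta$ of one of the pairs. Extend $\Gamma$ by two segments into a path $\Gamma'$ joining such a pair. This changes the integral by at most $C\delta$. Use coordinates in which the pair is $(0,e_1)$, and let $1+E$ be the length of $\Gamma'$.

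Apply Lemma \ref{l:lipschitz} with $\eta=\xi^{1/8}$. It gives a $1$-Lipschitz function $u$ such that
\[
\int_{\Gamma'}(1+t\xi\phi)\,ds\ge1+E\,(1-C\xi m/\eta)+t\xi X(u)\ge1+\beta\cE(u)+t\xi X(u),
\]
where $\beta=1-C\xi^{1/8}$. Replacing $u$ by its interpolation in $\cU$ does not increase $\cE(u)$, and changes $X(u)$ by at most $G$. Hence
\[
\int_\Gamma(1+t\xi\phi)\,ds\ge1-H-C\delta,\qquad H=\sup_{u\in\cU,\ |u'|\le1}\big(-t\xi X(u)-\beta\cE(u)\big).
\]
There is one variable $H$ for each pair, and they all have the same law. The Sudakov--Fernique inequality applies to Gaussian processes with equal means. Together with \eqref{e:increments}, \eqref{e:scaling} and Theorem \ref{t:opw}, it gives
\[
\E H\le(\sqrt{2\pi}\,t\xi)^{4/3}\beta^{-1/3}\,\E M_L=(t^{4/3}+o(1))\Lambda .
\]
Moreover $\Var X(u)\le\int_0^1\!\int_0^1\ln(1/|s-s'|)\,ds\,ds'\le C$. By Gaussian concentration, $\P(H>\E H+\delta)\le e^{-c\delta^2/\xi^2}$. A union bound over the pairs ends the proof, since $\delta=o(\Lambda)$.
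\end{proof}

\subsection{Lower bound on $\lambda$}\label{s:lambda}

\begin{prop}\label{p:lambda}
We have $\lambda\ge(c_*-o(1))\,\xi^{4/3}$.
\end{prop}

In this subsection only, $L$ is the smallest power of $2$ with $m=\ln L\ge\xi^{-1/2}$. The objects $\phi,S,G,X,\Lambda$ are defined with this value. Thus $\xi^2m^2\le C\xi=o(\Lambda)$. Let $\cU_0=\{u\in\cU:\cE(u)\le1/2\}$. Every $u\in\cU_0$ satisfies $\int|u'|\le1$.

We first reverse the comparison of Section \ref{s:polygon}.

\begin{lemma}\label{l:reverse}
We have $\E\sup_{\cU_0}(\xi X-\cE)\ge(1-o(1))\Lambda$.
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ and put $\sigma=\sqrt{2\pi}\,\xi$ and $M'=\sup_\cU(\sigma V-\cE/2)$. Outside $\cU_0$ we have $\sigma V-(1+\theta)\cE\le M'-1/4\le M'^2$. The supremum over $\cU_0$ is non-negative. By \eqref{e:scaling} and Theorem \ref{t:opw}, $\E M'^2\le C\Lambda^2$ and
\begin{equation}\label{e:restrict}
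\E\sup_{\cU_0}\big(\sigma V-(1+\theta)\cE\big)\ge\big((1+\theta)^{-1/3}-o(1)\big)\Lambda .
\end{equation}

Let $\cW$ be a white noise on $\R^2$. Let $\bar u$ be the step function equal to $u(j/L)$ at the points nearest to $j/L$. We can realize $V(u)$ as $\cW(\chi_{\bar u})$. The process $Z_1(u)=V(u)-\cW(\chi_u)$ has variance $\int|u-\bar u|\le1/L$. Its increments have variance at most $4\|u-v\|_\infty$. Lemma \ref{l:dudley} gives $\E\sup_{\cU_0}|Z_1|\le C$.

Now put $\Pi(\omega)=\Psi(|\omega|/L)-\Psi(|\omega|)$ and write
\[
1=\frac{\omega_2^2}{|\omega|^2}\,\Pi(\omega)+\frac{\omega_1^2}{|\omega|^2}\,\Pi(\omega)+\Psi(|\omega|)+\big(1-\Psi(|\omega|/L)\big).
\]
Integrate this identity against $\frac1{2\pi}\hat\chi_u\overline{\hat\chi_v}$. It shows that the process $\sqrt{2\pi}\,\cW(\chi_u)$ has the law of a sum of four independent centered Gaussian processes,
\[
\big(X(u)-X(0)\big)+X'(u)+Z_2(u)+Z_3(u).
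\]
We bound the last three.
\begin{itemize}
\item For a copy $\phi'$ of $\phi$, we have $X'(u)=\int\chi_u\,\partial_1\phi'=-\int_0^1\phi'(s,u(s))\,u'(s)\,ds$. So $|X'|\le S'\sqrt{2\cE}$ on $\cU_0$, where $S'$ is a copy of $S$. By Lemma \ref{l:sup},
\[
\E\sup_{\cU_0}(\xi X'-\theta\cE)\le\xi^2\,\E S^2/(2\theta)\le C\xi/\theta .
\]
\item $Z_2(u)$ is the integral of $\chi_u$ against a smooth stationary Gaussian field whose law does not depend on $L$. So $\E\sup_{\cU_0}|Z_2|\le C$.
\item The function $1-\Psi(|\omega|/L)$ is at most $C$ times the average of $|e^{i\omega\cdot z}-1|^2$ over $|z|\le1/L$. Hence
\[
\E Z_3(u)^2\le C\sup_{|z|\le1/L}\|\chi_u-\chi_u(\cdot+z)\|_2^2\le C/L,
\]
where we used $\int|u'|\le1$. The increments of $Z_3$ have variance at most $2\pi\|u-v\|_\infty$. Lemma \ref{l:dudley} gives $\E\sup_{\cU_0}|Z_3|\le C$.
\end{itemize}
As $\E X(0)=0$, the left-hand side of \eqref{e:restrict} is at most $\E\sup_{\cU_0}(\xi X-\cE)+C\xi/\theta$. Let $\xi\to0$ and then $\theta\to0$.
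\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lambda}]
Set $r=1/(mL)$ and $U=\E\,T_1(0,e_1;B(0,3))\in(0,\infty)$. By \eqref{e:weyl},
\[
T_1=r^{-\lambda}e^{\xi\phi}\,e^{\xi\phi_{r,1/L}}\cdot T_r,
\]
and $\phi$, $\phi_{r,1/L}$, $T_r$ are independent. We have $\E e^{\xi\phi_{r,1/L}(z)}=m^{\xi^2/2}$ for all $z$. Conditioning on $T_r$ and using Fubini's theorem along nearly optimal paths, we get for $|a-a'|=r$
\[
\E\big(e^{\xi\phi_{r,1/L}}\cdot T_r\big)(a,a';B(a,3r))\le m^{\xi^2/2}\,rU .
\]
Condition now on $\phi$ and concatenate such paths. We obtain
\begin{equation}\label{e:selfconsistent}
U\le r^{-\lambda}m^{\xi^2/2}\,U\,\E I,\qquad I=\inf\sum_{i<N}r\sup_{B(a_i,3r)}e^{\xi\phi},
\end{equation}
where the infimum is over the sequences $(a_0=0,\dots,a_N=e_1)$ in $B(0,2)$ with steps of length exactly $r$.

Let $u$ minimize $\xi X+\cE$ on $\cU_0$. Comparing with the zero function gives $\cE(u)\le2\xi S$. Therefore the weighted length $J$ of the graph of $u$ satisfies
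\[
J=\int_0^1e^{\xi\phi(s,u(s))}\sqrt{1+u'(s)^2}\,ds\le1+\xi X(u)+\cE(u)+3\xi^2S^2e^{\xi S}.
\]
By Lemma \ref{l:reverse}, the symmetry of $X$ and Lemma \ref{l:sup}, $\E J\le1-(1-o(1))\Lambda$.

Cut the graph at its successive first exits from balls of radius $r$, and reach $e_1$ by two additional steps of length $r$. Each complete piece has length at least $r$. On $B(a_i,3r)$ the field $\phi$ exceeds its values on the corresponding piece by at most $4G/m$. Hence
\[
I\le e^{4\xi G/m}J+2re^{\xi S}.
\]
Since $J\le2e^{\xi S}$, Lemma \ref{l:sup} gives $\E I\le\E J+C\xi\le1-(1-o(1))\Lambda$. Taking logarithms in \eqref{e:selfconsistent} yields $\lambda(m+\ln m)\ge(1-o(1))\Lambda-\xi^2\ln m$, which is the result.
\end{proof}

\subsection{Proof of Theorem \ref{t:local}}\label{s:prooflocal}

We return to $m\approx\xi^{-3/4}$. Let $\cB=\{q:T^-_{\rho,q}<1-\delta\}$. This set is $\xi^{10}$-sparse by Proposition \ref{p:euclid}. Let $\cG$ be the intersection of the following local events:
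\begin{itemize}
\item $1-\delta\le T^-\le T^+\le1+\delta$;
\item the events of Proposition \ref{p:polygon} for $t\in\{1-\epsilon,1,1+\epsilon\}$;
\item every animal $\cA\subset B(0,4L)$ satisfies $|\cA\cap\cB|\le\xi|\cA|+\xi L$.
\end{itemize}
For the last event, use Lemma \ref{l:greedy} with $n=\sqrt L$ and a union bound over $q_0$. We get $\P(\cG)\ge1-\xi^8$. We work on $\cG$ and write $w_t=1+t\xi\phi$. For $t\le2$, this function takes its values in $[1/2,2]$ on $B(0,5)$.

\paragraph{From a path to its skeleton.}
Let $\Gamma=(a_0,\dots,a_N)$ be a spanning $\rho$-skeleton inscribed in a path $P'$. Then, for $t\in[0,2]$,
\begin{equation}\label{e:skeleton}
\int_{P'\cap B(0,5)}w_t\,dT_\rho\ge(1-C\delta)\int_\Gamma w_t\,ds .
\end{equation}
Indeed, between its visits to $a_i$ and $a_{i+1}$ the path goes from $a_i$ to $\partial B(a_i,\rho)$. If the site of $a_i$ is not in $\cB$, this crossing has $T_\rho$-length at least $(1-\delta)\rho$. The segment $[a_i,a_{i+1}]$ has length at most $(1+\delta)\rho$, and $w_t$ varies by at most $C\xi G\le C\delta$ on $B(a_i,2\rho)$. So the crossing contributes at least $1-C\delta$ times as much as the segment. Finally, $N\ge L/2$ and each site contains at most $C$ of the $a_i$. Hence at most $C\xi N$ indices have their site in $\cB$, and their segments carry a proportion at most $C\xi$ of $\int_\Gamma w_t\,ds$.

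\paragraph{Using minimality.}
Let $P'$ be the part of the geodesic $P$ from $x$ to some point $y$ with $|x-y|=1$. Compare $P'$ with the paths from $x$ to $y$ inside $B(x,3)$. This shows that the $T_1$-length of $P'\cap B(0,5)$ is at most $e^{2\xi\sqrt m}\,T^+\le1+C\delta$. By $w_1\le e^{\xi\phi}$, \eqref{e:weyl} and Proposition \ref{p:lambda},
\begin{equation}\label{e:minimal}
\int_{P'\cap B(0,5)}w_1\,dT_\rho\le e^{-\lambda m}(1+C\delta)\le1-(1-\epsilon^2)\Lambda .
\end{equation}

\paragraph{Proof of Item 1.}
Here $P'=P$, and the last exit $\rho$-skeleton of $P$ is spanning. Take $t=1+\epsilon$. By \eqref{e:skeleton} and Proposition \ref{p:polygon},
\[
\int_Pw_t\,dT_\rho\ge1-(t^{4/3}+2\epsilon^2)\Lambda .
\]
Since $tw_1-w_t=\epsilon$, we get from \eqref{e:minimal}
\[
\epsilon\int_PdT_\rho\le\epsilon+(t^{4/3}-t+4\epsilon^2)\Lambda\le\epsilon+\Big(\frac\epsilon3+C\epsilon^2\Big)\Lambda .
\]

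\paragraph{Proof of Item 2.}
We may assume that $n$ is the first index with $|b_n-x|\ge1$. Let $y$ be a point of $P$ between $b_{n-1}$ and $b_n$ with $|x-y|=1$. The last exit $\rho$-skeleton $\Gamma$ of $(b_0,\dots,b_{n-1})$ is spanning and is inscribed in $P'$. It is not longer than $(b_0,\dots,b_n)$. By \eqref{e:skeleton} and \eqref{e:minimal},
\[
\int_\Gamma w_1\,ds\le1-(1-2\epsilon^2)\Lambda .
\]
Take $t=1-\epsilon$. Since $w_t-tw_1=\epsilon$, Proposition \ref{p:polygon} gives
\[
\epsilon\int_\Gamma ds\ge\epsilon+(t-t^{4/3}-3\epsilon^2)\Lambda\ge\epsilon+\Big(\frac\epsilon3-C\epsilon^2\Big)\Lambda .
\]
This ends the proof of Theorem \ref{t:local}. \qed

\section{Proofs of the main results}\label{s:proofs}

In this section $\epsilon$ and $\gamma$ are fixed and small, and the scale $r$ tends to $0$. Since $\Lambda/m=c_*\xi^{4/3}$ and $\xi\sim\gamma/2$, it suffices to prove the bounds $1+(\frac13\pm C\epsilon)\Lambda/m$.

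\subsection{Bad sites}

Let $\osc(r,q)$ be the oscillation of $\phi_{r,1}$ on $B(rq,5r)$. A site $q$ is \emph{bad} at scale $r$ if $\cG_{r,q}$ fails or if $\osc(r,q)>\sqrt m$. Otherwise it is \emph{good}. Let $\cB_r$ be the set of bad sites, and set
\[
Y_{r,q}=e^{\xi\osc(r,q)}\,(e^{\xi S}T^+)_{r,q}.
\]

\begin{lemma}\label{l:bad}
Let $\beta\in(0,1)$ and $M\ge1$. Almost surely, for all small enough $r\in\{\beta^k\}$ and all animals $\cA\subset B(0,M/r)$,
\begin{align}
|\cA\cap\cB_r|&\le C\xi^4|\cA|+C\ln^2(1/r),\label{e:badcount}\\
\sum_{q\in\cA\cap\cB_r}Y_{r,q}+\max_{q\in\cA}Y_{r,q}&\le C\xi^3|\cA|+r^{-1/2}.\label{e:badweight}
\end{align}
\end{lemma}

\begin{proof}
By Theorem \ref{t:local} and Lemma \ref{l:osc}, $\cB_r$ is $\xi^8$-sparse. Apply Lemma \ref{l:greedy} with $n=\ln^2(1/r)$ and take a union bound over $q_0$. The Borel--Cantelli lemma gives \eqref{e:badcount}.

For $j\ge1$, the event $Y_{r,q}>2^j$ implies $e^{\xi\osc(r,q)}>2^{j/3}$ or $(e^{\xi S}T^+)_{r,q}>2^{2j/3}$. We have $\|e^{\xi S}T^+\|_{50}\le C$. Together with Lemma \ref{l:osc}, this shows that $\{q:Y_{r,q}>2^j\}$ is $C2^{-30j}$-sparse. Therefore, almost surely, for all small $r$:
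\begin{itemize}
\item $Y_{r,q}\le r^{-1/4}$ for all $q\in B(0,M/r)$;
\item for each $j$ with $2^j\le r^{-1/4}$, at most $C2^{-15j}|\cA|+C\ln^2(1/r)$ sites of $\cA$ satisfy $Y_{r,q}>2^j$.
\end{itemize}
Bound the terms with $Y_{r,q}\le1/\xi$ by means of \eqref{e:badcount}, and sum the other terms over the dyadic ranges of $Y_{r,q}$. This gives \eqref{e:badweight}.
\end{proof}

We work on the almost sure event where Lemma \ref{l:bad} holds for $\beta\in\{\rho,\delta\rho/2\}$ and all integers $M$. Let $f$ be continuous, and let $P$ be a geodesic of $D_{h+f}$. We have
\[
D_{h+f}=r^{-\lambda}e^{\xi f_r}\cdot T_r,\qquad f_r=\phi_{r,1}+(h-\phi_{0,1})+f .
\]
For small $r$ and every site $q$ of $P$, the oscillation of $f_r$ on $B(rq,5r)$ is at most $\osc(r,q)+1$, by uniform continuity. So the rescaled version of Theorem \ref{t:local} applies to all the sub-arcs of $P$ which start in a good site.

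\subsection{Proof of the upper bound in Theorem \ref{t:main}}

Let $A_k$ be the $T_{\rho^k}$-length of $P$. It is finite by (P3). Let $k$ be large, $r=\rho^k$, and let $\cA$ be the set of sites of $P$ at scale $r$. As $P$ is not constant, $r|\cA|$ stays bounded away from $0$. By \eqref{e:length} and \eqref{e:badcount},
\begin{equation}\label{e:cover}
r|\cA|\le50A_k .
\end{equation}

Cut $P$ at its successive first exits from balls of radius $r$. We get finitely many complete pieces, and possibly a remainder. A complete piece which starts in a good site has $T_r$-length at least $(1-\delta)r$. By Item 1 of Theorem \ref{t:local}, its $T_{\rho r}$-length is at most $(1+(\frac13+C\epsilon)\Lambda)r$.

All the pieces which start in a given site $q$, however many they are, lie in $\overline B(rq,2r)$. Apply \eqref{e:diam} to the first and the last point of $P$ in this ball. As $P$ is a geodesic, its part inside the ball has $T_r$-length at most $Cre^{\xi\osc(r,q)}T^+_{r,q}$. By \eqref{e:weyl} and $\lambda\ge0$, the $T_{\rho r}$-length of this part is at most $CrY_{r,q}$. We use this bound for the bad sites and for the remainder. With \eqref{e:badweight} and \eqref{e:cover}, we obtain
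\[
A_{k+1}\le\frac{1+(\frac13+C\epsilon)\Lambda}{1-\delta}\,A_k+Cr\big(\xi^3|\cA|+r^{-1/2}\big)\le\Big(1+\big(\tfrac13+C\epsilon\big)\Lambda\Big)A_k
\]
for all large $k$. By \eqref{e:cover} again, $P$ is covered by $O\big(\rho^{-k}e^{k(1/3+C\epsilon)\Lambda}\big)$ squares of side $\rho^k=e^{-mk}$. Hence $\overline\dim_MP\le1+(\frac13+C\epsilon)\Lambda/m$. \qed

\subsection{Proof of the lower bound in Theorem \ref{t:main}}

For a sub-arc $\sigma$ of $P$, let $\ell(\sigma,r)$ be the infimum of the Euclidean lengths of the sequences which are inscribed in $\sigma$, join its endpoints, and have steps at most $r$. This quantity is non-increasing in $r$. It is at least the distance $R(\sigma)$ between the endpoints.

\paragraph{One block of scales.}
Let $\beta=\delta\rho/2$. We claim that for all small $r\in\{\beta^k\}$ and all $\sigma$ with $R(\sigma)\ge r\ln^3(1/r)$,
\begin{equation}\label{e:growth}
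\ell(\sigma,2\beta r)\ge\Big(1+\big(\tfrac13-C\epsilon\big)\Lambda\Big)\ell(\sigma,2r).
\end{equation}
Let $(b_j)$ be an admissible sequence with steps at most $2\beta r=\delta\rho r$, and let $(a_0,\dots,a_N)$ be its last exit $r$-skeleton. Then $N\ge\frac12\ln^3(1/r)$. Each site contains at most $C$ of the $a_i$. By \eqref{e:badcount}, at most $\xi N$ of them lie in a bad site. For every other $i<N$, Item 2 of Theorem \ref{t:local} applies to the part of $(b_j)$ between $a_i$ and $a_{i+1}$. So the length of $(b_j)$ is at least
\[
(1-\xi)\,Nr\,\Big(1+\big(\tfrac13-C\epsilon\big)\Lambda\Big).
\]
On the other hand, the skeleton followed by the endpoint of $\sigma$ has steps at most $2r$. Thus $\ell(\sigma,2r)\le(1+\delta)Nr+r\le(1+2\delta)Nr$. This proves \eqref{e:growth}.

\paragraph{Separated points.}
As $\ln(1/\beta)=(1+o(1))m$, the factor in \eqref{e:growth} is at least $\beta^{1-s}$, where $s=1+(\frac13-C\epsilon)\Lambda/m$ with a larger $C$. Suppose that $R=R(\sigma)$ is small and that $r\le R$. Iterate \eqref{e:growth} over the scales $\beta^k$ between $r$ and $R/\ln^3(1/r)$. We get
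\[
\ell(\sigma,r)\ge c_\gamma R\,(R/r)^{s-1}\ln^{-3}(1/r),
\]
where $c_\gamma>0$ depends only on $\gamma$. The last exit $r$-skeleton of the path $\sigma$ has steps equal to $r$, so it has at least $\ell(\sigma,r)/r$ vertices. Hence $\sigma$ contains at least $c_\gamma(R/r)^s\ln^{-3}(1/r)$ points at mutual distances at least $r$.

\paragraph{A Cantor set.}
Fix $s'\in(0,s)$ and $\theta>0$. Let $R_0$ be small and $R_{j+1}=R_j^{1+\theta}$. Start from one sub-arc with $R(\sigma)=R_0$.

By the previous paragraph, a sub-arc with $R(\sigma)=R_j$ contains at least $(R_j/R_{j+1})^{s'}$ points at mutual distances at least $4R_{j+1}$. From each of them, follow $\sigma$ in a suitable direction until the first exit from the ball of radius $R_{j+1}$. This defines the children of $\sigma$. They are contained in $\sigma$, and their endpoints are at distance $R_{j+1}$. By induction, the arcs of generation $j$ are at mutual distances at least $2R_j$.

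Give mass $1$ to the initial arc and split the mass of each arc equally among its children. This defines a probability measure on $P$. A set of diameter $d\in[R_{j+1},R_j)$ meets at most one arc of generation $j$, so its mass is at most
\[
(R_j/R_0)^{s'}\le R_0^{-s'}d^{\,s'/(1+\theta)}.
\]
The mass distribution principle gives $\dim_HP\ge s'/(1+\theta)$. Let $s'\to s$ and $\theta\to0$. \qed

\subsection{Proof of Corollary \ref{c:main}}

On the event $\cG$, consider a $T_1$-geodesic from $0$ stopped at the unit circle. Combine \eqref{e:skeleton}, Proposition \ref{p:polygon} with $t=1$, and the first inequality of \eqref{e:minimal}. This gives
\[
1-(1+2\epsilon^2)\Lambda\le e^{-\lambda m}(1+C\delta).
\]
As $\epsilon$ is arbitrary, this and Proposition \ref{p:lambda} yield $\lambda\sim c_*\xi^{4/3}$. Since $d_\gamma=(2+\gamma^2/2)/(1-\lambda)$, we have $d_\gamma-2\sim2\lambda\sim6\kappa\gamma^{4/3}$. \qed

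\appendix

\section{Gaussian estimates}

For $j\ge1$, the derivatives of order $j$ of $\phi_{1,b}$ have variances bounded uniformly in $b$. By the Sobolev embedding,
\begin{equation}\label{e:gradient}
\E\sup_{B(0,5)}|\nabla\phi_{1,b}|\le C .
\end{equation}

\begin{lemma}\label{l:sup}
Let $L\ge e$ be real and $m=\ln L$. Let $S=\sup_{B(0,5)}|\phi_{1/L,1}|$ and $G=L^{-1}\sup_{B(0,5)}|\nabla\phi_{1/L,1}|$. For all $s\ge0$,
\[
\P(S>Cm+s)\le e^{-s^2/(2m)},\qquad\P(G>C\sqrt m+s)\le e^{-s^2/C}.
\]
\end{lemma}

\begin{proof}
Cover $B(0,5)$ by $CL^2$ balls of radius $1/L$ centered in it. By scaling, \eqref{e:gradient} and the Borell--TIS inequality, the supremum of $L^{-1}|\nabla\phi_{1/L,1}|$ on each ball has a uniform Gaussian tail. A union bound gives the estimate on $G$. Next, $S$ is at most $G$ plus the maximum of the absolute values of $CL^2$ centered Gaussian variables of variance $m$. So $\E S\le Cm$, and the Borell--TIS inequality concludes.
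\end{proof}

\begin{lemma}\label{l:osc}
For all $r<1$, $s\ge C$ and finite $A\subset\Z^2$,
\[
\P\big(\osc(r,q)>s\text{ for all }q\in A\big)\le e^{-s^2|A|/C}.
\]
\end{lemma}

\begin{proof}
By scaling, we may consider the oscillations of $\phi_{1,b}$ on the balls $B(q,5)$. Their sum $\Sigma$ over $q\in A$ has mean at most $C|A|$ by \eqref{e:gradient}. It is the supremum, over the choices of $x_q,y_q\in B(q,5)$, of
\[
\sum_{q\in A}\big(\phi_{1,b}(x_q)-\phi_{1,b}(y_q)\big)=\int\nabla\phi_{1,b}\cdot d\nu .
\]
Here $\nu$ is a vector measure carried by the segments $[y_q,x_q]$. It has total variation at most $10|A|$, and at most $C$ in each unit ball. Now $\Psi(|\omega|)\le C(1+|\omega|^2)^{-3/2}$, and the right-hand side is a multiple of the Fourier transform of $e^{-|x|}$. By \eqref{e:spectral}, the variance of the integral above is at most
\[
\frac1{2\pi}\int|\hat\nu(\omega)|^2\Psi(|\omega|)\,d\omega\le C\iint e^{-|x-y|}\,|\nu|(dx)\,|\nu|(dy)\le C|A| .
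\]
Apply the Borell--TIS inequality to the event $\Sigma>s|A|$.
\end{proof}

\begin{lemma}\label{l:dudley}
Let $Z$ be a separable centered Gaussian process on $\cU_0$ such that $\E Z(u)^2\le C/L$ and $\E(Z(u)-Z(v))^2\le C\|u-v\|_\infty$. Then $\E\sup_{\cU_0}|Z|\le C'$ for a universal constant $C'$.
\end{lemma}

\begin{proof}
Let $\eta\le1/L$. Round the values $u(j/L)$ to multiples of $\eta$. The increments become $\eta n_1,\dots,\eta n_L$, where the $n_j$ are integers with $\sum|n_j|\le1/\eta+L\le2/\eta$. There are at most $(C/(\eta L))^L$ such sequences. The canonical metric of $Z$ has diameter at most $C/\sqrt L$. Dudley's entropy integral is therefore at most
\[
\int_0^{C/\sqrt L}\sqrt{L\ln_+\big(C/(s^2L)\big)}\,ds\le C .\qedhere
\]
\end{proof}

\section{Approximation of a path by a Lipschitz graph}

The proof below is the classical truncation by the maximal function.

\begin{lemma}\label{l:lipschitz}
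Let $\Gamma$ be a polygonal path from $0$ to $e_1$ of length $1+E$, and let $\eta\in(0,1/4]$. There is a $1$-Lipschitz function $u$ on $[0,1]$, with $u(0)=u(1)=0$, such that $\cE(u)\le(1+\eta)E$ and, for every continuous $g$,
\[
\Big|\int_\Gamma g\,ds-\int_0^1g(s,u(s))\,ds\Big|\le\frac{5E}\eta\,\sup|g|,
\]
the supremum being taken over the convex hull of $\Gamma$.
\end{lemma}

\begin{proof}
Parametrize $\Gamma=(x,y)$ by arc length on $[0,\ell]$, where $\ell=1+E$. Then $1-x'\ge0$ and $\int_0^\ell(1-x')=E$. Let $O$ be the union of the relatively open intervals $I\subset[0,\ell]$ with $\int_I(1-x')>\eta|I|$. A finite family of intervals has a subfamily with the same union and overlap at most $2$. Hence $|O|\le2E/\eta$.

If $\tau\notin O$ and $\tau'\ne\tau$, then
\[
\frac{x(\tau')-x(\tau)}{\tau'-\tau}\ge1-\eta .
\]
The squared slope of the corresponding chord is thus at most $(1-\eta)^{-2}-1\le4\eta$. The chord between the two endpoints is horizontal.

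Let $\widetilde\Gamma=(\tilde x,\tilde y)$ agree with $\Gamma$ on the closed set $O^c\cup\{0,\ell\}$ and be affine on the complementary intervals. This curve is $1$-Lipschitz, and it parametrizes the graph of a function $u$ with $u'^2\le4\eta\le1$. The graph has length at most $\ell$, so
\[
E\ge\int_0^1\big(\sqrt{1+u'^2}-1\big)\ge\frac{\cE(u)}{1+\eta}.
\]
Finally, $\int_0^1g(s,u(s))\,ds=\int_0^\ell g(\widetilde\Gamma)\,\tilde x'$. As $1-\tilde x'$ is non-negative with integral $E$, this differs from $\int_0^\ell g(\widetilde\Gamma)$ by at most $E\sup|g|$. The latter integral differs from $\int_0^\ell g(\Gamma)$ by at most $2|O|\sup|g|$.
\end{proof}

\end{document}
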